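\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}

\title{Recognizing link complements is NP-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that it is in NP to decide whether a triangulated $3$-manifold bounded by tori embeds in the $3$-sphere, that is, whether it is the complement of a link. De Mesmay, Rieck, Sedgwick and Tancer proved that this problem is NP-hard, so it is NP-complete. The previous upper bound, due to Matou\v{s}ek, Sedgwick, Tancer and Wagner, was a tower of exponentials. Our main step shows that if some Dehn filling of the manifold is the $3$-sphere, then this holds for a filling whose slopes have polynomially many bits. It follows that it is NP-complete to decide whether a $2$-complex has an embedding in $\R^3$ whose regular neighborhood is bounded by spheres and tori. Boundary components of higher genus are not covered.
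\end{abstract}

\section{Introduction}

Planarity of graphs is decidable in linear time~\cite{HT}, and the Hanani--Tutte theorem reduces it to linear algebra over $\Z_2$. Fulek and Kyn\v{c}l~\cite{FK} extended the algebraic approach to the question whether a map of a graph into a surface can be approximated by embeddings. They placed that question under two more general problems about $2$-dimensional complexes: embeddability in some $3$-manifold, called thickenability, and embeddability in $\R^3$. The first problem has since been solved in polynomial time~\cite{FT,BFR}. The complexity of the second has not been determined.

Passing to a thickening turns the second problem into the question whether a triangulated $3$-manifold $X$ embeds in $S^3$. Matou\v{s}ek, Sedgwick, Tancer and Wagner~\cite{MSTW} proved that this is decidable, with a tower of exponentials as the bound on the running time. De Mesmay, Rieck, Sedgwick and Tancer~\cite{dMRST} proved that it is NP-hard, already when $\partial X$ consists of tori. In that case we are asking whether $X$ is the complement of a link. If $\partial X$ is empty, the problem is in NP~\cite{Sch,Iv}, and for a single torus an algorithm was given by Jaco and Sedgwick~\cite{JS}. For an unbounded number of tori we are not aware of any earlier elementary upper bound. We determine the complexity of this case.

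\paragraph{Notation.}
Our $3$-manifolds are compact, connected and orientable. A manifold is \emph{toral} if its boundary is a possibly empty union of tori. A triangulation is a set of tetrahedra with face pairings. Two barycentric subdivisions make it simplicial. A \emph{slope} on a torus is a primitive class in $H_1$, up to sign. \emph{Filling} along a slope means attaching a solid torus with this meridian.

Every triangulated torus has a basis of $H_1$ formed by two simple closed edge paths. We fix one and call it \emph{standard}. The \emph{size} of a class is the largest absolute value of its coordinates. Coordinates are intersection numbers, so the size of a closed edge path is at most its length times a polynomial in the number of triangles. For a matrix $A$, let $\|A\|$ be the largest absolute value of an entry. The letters $c,C$ denote positive absolute constants and $\poly$ denotes a fixed polynomial. They may change between occurrences.

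\paragraph{Instance.} A triangulated toral manifold $X$ with $t$ tetrahedra.

\paragraph{Question.} Does $X$ embed in $S^3$?

\medskip
By Fox's theorem~\cite{Fox}, the answer is positive if and only if some filling of all the boundary tori of $X$ is $S^3$. We then call the instance \emph{positive}.

\subsection{The result}

\begin{theorem}\label{thm:np}
Deciding whether a triangulated toral manifold embeds in $S^3$ is in NP. Hence, by~\cite{dMRST}, it is NP-complete.
\end{theorem}

In particular, the problem can be solved in time $2^{\poly(t)}$. Theorem~\ref{thm:np} rests on the following bound.

\begin{theorem}\label{thm:slopes}
Every positive instance with $t$ tetrahedra can be filled to $S^3$ along slopes of size at most $2^{\poly(t)}$.
\end{theorem}

Exponential size is unavoidable, as layered triangulations of the solid torus show.

\begin{corollary}\label{cor:complex}
It is NP-complete to decide whether a connected $2$-complex has a piecewise linear embedding in $\R^3$ whose regular neighborhood is bounded by spheres and tori. For connected $2$-complexes with first Betti number at most $1$, embeddability in $\R^3$ is in NP.
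\end{corollary}

\paragraph{Volume in place of tetrahedra.}
The algorithm of~\cite{MSTW} finds one meridian of bounded length, fills along it, and starts again. The next meridian is then bounded only in terms of a larger triangulation, and the bounds compound.

We also fill one slope at a time, but we retriangulate after each step. A filling lowers the hyperbolic volume by a definite amount, and the thick part of a hyperbolic manifold has a triangulation whose size depends only on its volume. So the manifolds we work with stay of polynomial size. Everything else is recorded in gluing matrices, to which each step \emph{adds} polynomially many bits. When no volume is left, the remaining conditions on the slopes are equations in $\mathrm{GL}_2(\Z)$, and these can be linearized.

Several ingredients are adapted from earlier work. The bound on thin parts (Claim~\ref{cl:length}) follows the idea of White's diameter bound~\cite{Wh}; see also~\cite{AL}. The volume estimates (Claim~\ref{cl:volume}) use the method of Agol, Storm and Thurston~\cite{AST}. Claim~\ref{cl:linear} is a quantitative relative of the results on knapsack problems in hyperbolic groups~\cite{MNU}. The certificate uses the crushing procedure of Jaco and Rubinstein~\cite{JR,Bu}, as the certificates for $S^3$ do, and a planar surface supplied by~\cite{MSTW}.

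\paragraph{Organization and outline of the proof.}
Section~\ref{sec:prelim} introduces systems, which are trees of manifolds glued along tori, and proves the volume estimates. Section~\ref{sec:decomp} decomposes a triangulated manifold into geometric pieces. Section~\ref{sec:retri} bounds the cost of retriangulating a hyperbolic piece, and Section~\ref{sec:graph} solves systems with no hyperbolic pieces. We prove Theorem~\ref{thm:slopes} in Section~\ref{sec:proof}, Theorem~\ref{thm:np} in Section~\ref{sec:cert}, and Corollary~\ref{cor:complex} in Section~\ref{sec:complexes}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Systems}

Let $N\subset S^3$ be toral. Each torus of $\partial N$ bounds its own complementary region, which we call an \emph{outer side} of $N$. An outer side is a solid torus or has incompressible boundary. Since $S^3$ is simply connected, van Kampen's theorem gives the following.
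\begin{itemize}
\item[$(*)$] If $\partial N$ is nonempty and incompressible in $N$, then some outer side of $N$ is a solid torus.
\end{itemize}

\begin{definition}
A \emph{system} is a finite tree whose nodes, called \emph{pieces}, are toral manifolds with a basis of $H_1$ on every boundary torus. The edges at a piece correspond to its boundary tori, and every edge carries a gluing matrix in $\mathrm{GL}_2(\Z)$. There are four kinds of pieces:
\begin{itemize}
\item a \emph{fixed leaf} is a solid torus whose meridian is the first basis vector;
\item a \emph{free leaf} is a solid torus whose meridian is yet to be chosen;
\item a \emph{pants piece} is the product of a pair of pants and a circle, with bases $(f,q_i)$ for $i=1,2,3$, where $f$ is the fiber and $q_1+q_2+q_3=0$;
\item a \emph{triangulated piece} is a triangulated toral manifold with standard bases.
\end{itemize}
A \emph{solution} is a choice of meridians for the free leaves such that the glued manifold is $S^3$. The \emph{weight} of the system is the sum of $\log_2(8\|A\|)$ over all its gluing matrices $A$.
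\end{definition}

Inverting a matrix does not change its contribution to the weight. A product contributes at most as much as its factors together.

A family of solvable systems \emph{replaces} a system $\mathcal S$ if their free leaves partition those of $\mathcal S$, and if any solutions of its members together form a solution of $\mathcal S$. For example, if a piece of a solvable system is a connected sum, then the summands, each with the subtrees attached to it, replace the system.

\begin{claim}\label{cl:split}
Suppose that in some solution of $\mathcal S$, an outer side $O$ of a piece $N$ is a solid torus whose meridian $\alpha$ has size $s$ in the basis of $N$. Then $\mathcal S$ can be replaced by two systems. In the first, the subtree of $O$ is exchanged for a fixed leaf with meridian $\alpha$. The second consists of that subtree, one pants piece and two fixed leaves. The total weight grows by $O(1+\log s)$.
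\end{claim}

\begin{proof}
The exterior of the trefoil consists of a pants piece and two fixed leaves. Glue it to the subtree of $O$, matching the meridian of the trefoil with $\alpha$. By $(*)$ and Moser's classification of surgeries on torus knots~\cite{Mo}, the result is $S^3$ exactly when the subtree is a solid torus with meridian $\alpha$. So the two systems replace $\mathcal S$. The weight bound holds because $\alpha$ extends to a basis of size at most $s$.
\end{proof}

\subsection{Hyperbolic manifolds}

A toral manifold $N$ is \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume. Let $\varepsilon>0$ be smaller than a suitable absolute constant. The Margulis lemma~\cite{Th} and the collar estimate~\cite{BM} provide horospherical neighborhoods of the ends, which we call \emph{cusps}, and \emph{tubes} around the closed geodesics shorter than $\varepsilon$. They can be chosen with these properties:
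\begin{itemize}
\item their $1$-neighborhoods are embedded and disjoint;
\item their boundaries are flat tori of systole, and hence area, at least $c$;
\item the radius $R$ of every tube satisfies $e^{2R}\ge c/\varepsilon$;
\item outside them, the injectivity radius is at least $c\varepsilon$.
\end{itemize}
In particular, $N$ has at most $C\vol(N)$ cusps. Lengths of slopes are measured on these tori.

Let $N^0$ be obtained by removing the cusps and tubes. It is again a hyperbolic manifold~\cite{Ko}. In the metric inherited from $N$ it has bounded geometry at scale $\varepsilon$. Hence it has a triangulation by $\poly(\vol(N)/\varepsilon)$ tetrahedra that are uniformly bilipschitz to the regular tetrahedron of edge $\varepsilon$~\cite{Bow}; compare~\cite{KR}. We call this triangulation \emph{geometric}. A slope of length $\ell$ is then represented by a simple closed curve crossing at most $(\ell+1)\poly(\vol(N)/\varepsilon)$ edges. A bound of the same form holds for its size, and for the number of tetrahedra needed to fill along it.

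We use the $2\pi$-theorem of Gromov and Thurston~\cite{BH}: if some cusps of $N$ are filled along slopes longer than $2\pi$, the result has a complete negatively curved metric of finite volume. So the result is not $S^3$, and its boundary is incompressible.

For a toral manifold $M$, let $v(M)$ be the total volume of the hyperbolic pieces in its prime and JSJ decompositions. It is proportional to the simplicial volume~\cite{Th,So}, and it is at most twice the number of tetrahedra in any triangulation. By Thurston's Dehn filling theorem, $v(M)$ is a limit of values of $v$ on closed fillings of $M$.

\begin{claim}\label{cl:volume}
There is an absolute constant $\delta>0$ such that every hyperbolic $N$ satisfies:
\begin{itemize}
\item[(a)] $v(N(\alpha))\le\vol(N)-\delta$, if $N(\alpha)$ is the filling of one cusp along a slope $\alpha$ of length at most $2\pi$;
\item[(b)] $v(N^0)\le(1+C\varepsilon)\vol(N)$.
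\end{itemize}
\end{claim}

\begin{proof}
By Perelman's work, a closed Riemannian $3$-manifold $M$ of scalar curvature at least $-6$ has volume at least $v(M)$; see~\cite{AST}. The inequality extends to metrics glued from such pieces along tori, provided that along each torus the two outward mean curvatures (taken as traces) have nonnegative sum. Indeed, such a metric is a $C^0$-limit of smooth metrics of scalar curvature at least $-6-o(1)$; see~\cite{BaH} and~\cite[Section~10]{AST}.

Cut off a cusp along a horospherical torus of area $A$ on which a given slope has length $2\pi r\le\pi$. Insert the flat solid torus of radius $r$ with this meridian. The mean curvatures are $-2$ and $1/r\ge2$, so the gluing is allowed. The volume $A/2$ is exchanged for $Ar/2\le A/4$. Deep enough in a cusp, this can be done for any slope.

For (a), apply this to $\alpha$ at depth $\log2$, where $A\ge c$. Close the other cusps along arbitrary slopes in the same way. Every closed filling of $N(\alpha)$ thus has $v\le\vol(N)-c/4$.

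For (b), consider a tube of radius $R$ and boundary area $A$. It has volume $(A/2)\tanh R$ and mean curvature $2\kappa$, where $\kappa=\coth2R$. Exchange it for a cusp of curvature $-\kappa^2$. This cusp has the same mean curvature and volume at most $A/2$. Do so for all tubes, rescale to make the scalar curvature at least $-6$, and close all cusps as above. If $R$ is the smallest radius, the volume has grown by a factor of at most $\coth R\,\coth^32R\le1+C\varepsilon$.
\end{proof}

\section{Decomposing a triangulated manifold}\label{sec:decomp}

In this section a number or a class is \emph{small} if its size is at most $2^{\poly(n)}$.

\begin{claim}\label{cl:decomp}
Let $M$ be a toral manifold with $n$ tetrahedra that embeds in $S^3$. Then $M$ is a connected sum of manifolds, each glued along a tree from fixed leaves, pants pieces and triangulated hyperbolic pieces. The total number of pieces and tetrahedra is $\poly(n)$, and the hyperbolic pieces have total volume $v(M)$. All gluing matrices are small, and so are the matrices comparing the standard bases on $\partial M$ with the bases of the pieces.
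\end{claim}

\begin{proof}
We cut along spheres, then along tori, and finally describe the Seifert fibered pieces.

\paragraph{Cutting.}
Let $\Sigma$ be a union of disjoint, pairwise non-parallel normal spheres and tori, with $w$ normal discs. It cuts the tetrahedra into cells. All but at most $6n$ of the cells lie between two parallel discs, and we call those \emph{parallel}. Every complementary region of $\Sigma$ contains a cell that is not parallel, since no closed one-sided surface lies in $S^3$. Hence $\Sigma$ has $O(n)$ components.

The parallel cells form an interval bundle, attached to the other cells along $O(n)$ rectangles. A double cover of its base lies in two copies of $\Sigma$. So the base has $O(n)$ boundary edges and total genus $O(n)$. Using a spanning forest rooted in the boundary and a dual spanning forest, cut the base into polygons along $O(n)$ paths of length $O(w)$. Triangulate the polygons, and exchange the parallel cells for prisms over these triangles.

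After subdividing, we obtain a triangulation of $M$ cut along $\Sigma$ with $O(n)$ tetrahedra. On $\partial M$ it subdivides the given one. Its other boundary edges are homotopic to paths of length $O(nw)$ in $\Sigma$. Therefore the standard bases on the two copies of a torus of $\Sigma$ differ by a matrix of norm at most $\poly(n)\,w^2$. This is essentially the method of~\cite{La}.

\paragraph{Spheres.}
We build a maximal family $\Sigma$ of disjoint non-parallel normal spheres one sphere at a time, following King~\cite{Ki}. A closed normal surface disjoint from $\Sigma$ has a constant number of sheets over each component of the interval bundle. Such surfaces are thus described by $O(n)$ equations in $O(n)$ unknowns with bounded coefficients. The fundamental solutions have entries at most $2^{O(n)}$~\cite{HLP}.

Suppose that some normal sphere is disjoint from $\Sigma$ and not parallel to a component of it. One of its fundamental summands has positive Euler characteristic, so it is a sphere. That summand is not parallel to a component of $\Sigma$, for otherwise it would split off from the sum as a component. Adding it to $\Sigma$ multiplies $w+n$ by at most $2^{O(n)}$. After $O(n)$ steps the family is maximal, and $w$ is small.

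Cut along $\Sigma$ and cap the spheres with cones. By maximality, the resulting summands are irreducible. The closed ones are $3$-spheres, and we discard them.

\paragraph{Tori.}
The JSJ tori of an irreducible toral manifold with $m$ tetrahedra have a normal representative with $2^{O(m^2)}$ discs~\cite{Mi}; see also~\cite{La}. Cut the summands along them. The tori separate, so we get trees of triangulated pieces with small matrices. By Thurston's theorem, each piece is hyperbolic or Seifert fibered.

\paragraph{Seifert fibered pieces.}
Let $Z$ be such a piece, with $m\ge1$ boundary tori. By Cramer's rule, linear algebra on its chain complex produces only small numbers. This bounds the meridian if $Z$ is a solid torus. It also compares the two bases if $Z=T^2\times I$, which is a pants piece with a fixed leaf.

Assume that $Z$ is neither of these. Since $Z\subset S^3$, its base is planar. It contains essential annuli, and all of them are vertical. One is a vertex normal surface~\cite{JT}, and hence has small weight~\cite{HLP}. So the fiber $f$ is small on one boundary torus. If $m\ge2$, then every boundary torus injects into $H_1(Z;\Q)$, so $f$ is small on all of them.

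Let $a_1,\dots,a_r$ be the orders of the exceptional fibers. The torsion subgroup of $H_1(Z)/\langle f\rangle$ has order $a_1\cdots a_r$. Thus this product is small, and $r\le\poly(n)$. Removing the exceptional fibers leaves the product of a planar surface and a circle. Choose its section so that:
\begin{itemize}
\item the removed solid tori have meridians $a_ic_i+b_if$ with $0<b_i<a_i$, where $c_i$ is a boundary curve of the section;
\item the section meets all boundary tori of $Z$ but the first in small classes $q_2,\dots,q_m$.
\end{itemize}
On the first torus the section has the form $u+kf$ with $u$ small. In $H_1(Z;\Q)$ we have $f\neq0$ and
\[
u+kf+q_2+\dots+q_m=\Bigl(\sum_i b_i/a_i\Bigr)f .
\]
Evaluating a small integral cocycle that is nonzero on $f$ shows that $k$ is small. Finally, cut the planar surface into pairs of pants.
\end{proof}

\section{Retriangulating a hyperbolic piece}\label{sec:retri}

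\begin{claim}\label{cl:length}
Let $N$ be hyperbolic and triangulated with $m$ tetrahedra. The meridian of every tube, and every class in a standard basis of $\partial N$, has length at most $2^{\poly(m)}$.
\end{claim}

\begin{proof}
We may assume that the triangulation is simplicial. Push $\partial N$ deep into the cusps, put the vertices in general position, and straighten the simplices. This gives a map $g$ from $N$ to its interior, homotopic to the identity. By convexity of horoballs, we may assume that $g(\partial N)$ lies at depth greater than $1$ in the cusps.

Let $W$ be the tube or cusp in question, shrunk by a generic amount between $0$ and $1$. Shrinking changes lengths on the boundary by a bounded factor. A straight triangle has area at most $\pi$. By the coarea formula, we can choose the amount so that the straight triangles meet $\partial W$ in arcs of total length at most $4\pi m$. Put $Y=g^{-1}(W)$.

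If $W$ is a cusp, let $s$ be the basis curve in question. Fill $N$ along $s$, add the new solid torus to both $W$ and $Y$, and extend $g$ over it. In both cases $W$ is now a solid torus, and we have to bound the length of its meridian. The map $g\colon(Y,\partial Y)\to(W,\partial W)$ has degree one, so it is onto in homology. Hence some class $z\in H_2(Y,\partial Y)$ satisfies
\begin{equation}\label{eq:mer}
g_*(\partial z)\ne0\quad\text{in }H_1(\partial W).
\end{equation}
For every $z$, this class is a multiple of the meridian.

The lifts of the tube or cusp to hyperbolic space are disjoint convex sets. So $Y$ meets each simplex in disjoint convex sets, and these form a cell structure on $Y$ relative to $\partial Y$. The filling, if present, adds one $2$-cell attached along $s$ and one $3$-cell.

Consider the boundary matrix from $2$-cells to $1$-cells. Its dimensions are not bounded in terms of $m$. However, at most one of the convex sets in a triangle meets all three sides. So all columns but $q=O(m)$ have $\ell^1$-norm at most $2$, and we call them \emph{ordinary}. The other columns have norm at most $K=O(m)$.

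The ordinary columns are the edges of a signed graph. A maximal independent set of them is a forest together with at most one further column for each tree. This has two consequences.
\begin{itemize}
\item Modulo the ordinary columns, each unit vector is zero or, up to sign, a member of a fixed basis of the quotient. That basis has one member for each tree with no further column.
\item An integer vector $y$ in the span of the ordinary columns is a half-integral combination of them, with coefficients at most $\|y\|_1$ in absolute value.
\end{itemize}
By the first, the $q$ remaining columns still have norm at most $K$ in the quotient. By Cramer's rule, their relations there are spanned by integer vectors with entries at most $K^q$. By the second, each such relation, and each ordinary column outside the independent set, can be completed to a relation among all columns. So the relative $2$-cycles are spanned over $\Q$ by integer cycles with coefficients at most $2qK^{q+1}$.

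One of these cycles satisfies~\eqref{eq:mer}. Its boundary runs along the arcs in $\partial W$, so it has length at most $2qK^{q+1}\cdot4\pi m$. It represents a nonzero multiple of the meridian in a flat torus, and so it is at least as long as the meridian.
\end{proof}

\begin{claim}\label{cl:retri}
Let a hyperbolic piece $N$ of a system have $m$ tetrahedra. Exchange it for $N^0$, with a geometric triangulation, and one fixed leaf for each tube. The glued manifold does not change, and the weight grows by at most $\poly(m+\vol(N)/\varepsilon)$.
\end{claim}

\begin{proof}
By Claim~\ref{cl:length}, the old basis vectors and the meridians of the tubes have size at most $2^{\poly(m)}\poly(\vol(N)/\varepsilon)$ in the new standard bases. The number of tori involved is at most $C\vol(N)$.
\end{proof}

\section{Systems without triangulated pieces}\label{sec:graph}

Let $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and let $e_1,e_2$ be the unit vectors.

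\begin{claim}\label{cl:linear}
Let $B_0,\dots,B_k\in\mathrm{GL}_2(\Z)$ and $\beta=\prod_i8\|B_i\|$. Suppose that $x\in\Z^k$ satisfies
\begin{equation}\label{eq:knap}
B_kT^{x_k}B_{k-1}\cdots T^{x_1}B_0\,e_1=\pm e_1 .
\end{equation}
Then $x$ satisfies a system of at most $k$ linear equations all of whose integer solutions satisfy~\eqref{eq:knap}. Its coefficients lie in $\{0,\pm1\}$, and its right-hand sides are at most $\beta$ in absolute value.
\end{claim}

\begin{proof}
We use induction on $k$. For $k=0$ there is nothing to prove. Write $B_i=\left(\begin{smallmatrix}a_i&b_i\\c_i&d_i\end{smallmatrix}\right)$.

Suppose that some $c_i=0$. If $i=0$ or $i=k$, delete $B_i$ and the adjacent power of $T$, since both preserve $\pm e_1$. Otherwise we have
\[
B_{i+1}T^{x_{i+1}}B_iT^{x_i}=(B_{i+1}B_i)\,T^{x_i\pm x_{i+1}},
\]
and we treat $x_i\pm x_{i+1}$ as a single unknown. In both cases $k$ drops and $\beta$ does not grow.

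Now let all $c_i\ne0$, and view the matrices as fractional linear maps. Put $p_i=a_i/c_i$ and $r_i=-d_i/c_i$. Then
\[
B_i(\infty)=p_i,\qquad |B_i(z)-p_i|=\frac1{c_i^2\,|z-r_i|}.
\]
Suppose that $|p_{i-1}+x_i-r_i|\ge2$ for all $i$. By induction, the image of $\infty$ after the factor $B_i$ lies within distance $1$ of $p_i$. So the whole product does not fix $\infty$, contrary to~\eqref{eq:knap}.

Hence $|x_i|\le2+|p_{i-1}|+|r_i|\le\beta$ for some $i$. We record the value of this $x_i$ as an equation and merge two factors into
\[
B'=B_iT^{x_i}B_{i-1}=B_iB_{i-1}+x_i\begin{pmatrix}a_i\\c_i\end{pmatrix}\begin{pmatrix}c_{i-1}&d_{i-1}\end{pmatrix}.
\]
Each determinant is $\pm1$, so $|a_jd_j|\le|b_jc_j|+1$. It follows that
\[
|p_{i-1}|\max(|c_{i-1}|,|d_{i-1}|)\le2\|B_{i-1}\|,\qquad |r_i|\max(|a_i|,|c_i|)\le2\|B_i\|.
\]
Therefore $\|B'\|\le8\|B_i\|\,\|B_{i-1}\|$. Again $k$ drops and $\beta$ does not grow.
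\end{proof}

\begin{claim}\label{cl:graph}
A solvable system of weight $b$ without triangulated pieces has a solution whose meridians have size at most $2^{\poly(b)}$.
\end{claim}

\begin{proof}
Fix a solution. We describe its structure by equations of the form~\eqref{eq:knap}, and then pick a small solution of those.

\paragraph{Fibers that are meridians.}
Suppose that an outer side of a pants piece is a solid torus whose meridian is the fiber. Apply Claim~\ref{cl:split}. The pants piece filled along the fiber is a connected sum of two solid tori whose meridians are the fibers. So it can be exchanged for two fixed leaves, and the system splits once more.

The situation never arises at the pants piece of a trefoil, whose three meridians meet the fiber $2$, $3$ and $1$ times. Hence we do this at most once for each original pants piece, and the weight grows by $O(b)$ in total. We may now assume that the situation does not occur.

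A pants piece has incompressible boundary. It keeps this property when filled along one slope other than the fiber. Filled along two such slopes, it becomes a solid torus if one of them meets the fiber once, and otherwise its boundary stays incompressible. By $(*)$, at least two outer sides of every pants piece are solid tori.

\paragraph{Chains.}
Direct each edge of the tree towards a side that is not a solid torus, if it has one. Some node has no outgoing edge. If it is a leaf, then both sides of its edge are solid tori. If it is a pants piece, then one of the three meridians meets the fiber once, because no Seifert fibration of $S^3$ has three exceptional fibers. Each of the other two edges then has solid tori on both sides. Root the tree at an edge with this property.

Going down from the root, the facts above show that the side below every edge is a solid torus. They also show that every pants piece has a child whose meridian meets the fiber once. Call one such child \emph{minor} and the other child \emph{major}.

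Let the minor meridian be $\pm(nf+q_1)$ and the major one $xf+yq_2$. Then the union of the piece and its two children has meridian $(x+ny)f-yq_3$. Up to a fixed change of sign, the major meridian is thus multiplied by $T^n$. This holds for any values of $n,x,y$. We regard the integers $n$, one for each pants piece, as unknowns.

A \emph{chain} is a path that starts at a leaf and goes up for as long as it enters pants pieces as the major child. The chains partition the tree. Each ends as a minor child, or at the root edge. The meridian at the end of a chain arises from the meridian of its leaf by applying gluing matrices and powers $T^n$. The following conditions hold for our solution, and they suffice for the glued manifold to be $S^3$:
\begin{itemize}
\item[(i)] a chain that ends as the minor child of a piece with unknown $n$ ends with the meridian $\pm T^ne_2$;
\item[(ii)] the two meridians at the root edge meet once.
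\end{itemize}

\paragraph{Linearization.}
If a chain starts at a free leaf, its condition can be met for any values of the unknowns, by choosing the meridian of that leaf. The same is true of (ii) if one of the two chains at the root starts at a free leaf.

For a chain starting at a fixed leaf, condition (i) has the form~\eqref{eq:knap}. So does (ii) when both chains start at fixed leaves. Indeed, transport the first meridian down the second chain by the inverse matrices. The result must equal $\pm T^{n'}e_2$ for a new unknown $n'$. Each of these equations has $\beta\le2^{O(b)}$ and contains each unknown at most once.

Claim~\ref{cl:linear} now gives a solvable system of $O(b)$ linear equations in $O(b)$ integer unknowns. Its coefficients lie in $\{0,\pm1\}$, and its right-hand sides are at most $2^{O(b)}$. Such a system has an integer solution with entries at most $2^{\poly(b)}$~\cite{GS}. Choose the meridians of the free leaves accordingly. They are computed by multiplying $O(b)$ matrices of norm at most $2^{\poly(b)}$, so they have the required size.
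\end{proof}

\section{Proof of Theorem~\ref{thm:slopes}}\label{sec:proof}

Start with the system formed by $X$ and one free leaf on each boundary torus, glued by identity matrices. Put $V=v(X)+\delta+1=O(t)$ and $\varepsilon=cV^{-2}$, where $c$ is sufficiently small. We maintain a family of systems that replaces the initial one. Let $\Phi$ be the total volume of the hyperbolic pieces in the family. A hyperbolic piece is \emph{thick} if it has no closed geodesic shorter than $\varepsilon$ and carries a geometric triangulation.

\paragraph{Normalizing a piece.}
Let $M$ be a triangulated piece with $\poly(t)$ tetrahedra and $v(M)\le V-\delta$. It embeds in $S^3$, because its system is solvable. Exchange it for the pieces given by Claim~\ref{cl:decomp}, splitting the system along the connected sum. Then apply Claim~\ref{cl:retri} to each new hyperbolic piece repeatedly, until the piece is thick.

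Every application except the last adds a cusp, and multiplies the volume by at most $1+C\varepsilon$ by Claim~\ref{cl:volume}(b). By the choice of $\varepsilon$, performing $CV+1$ applications on each piece raises the total volume by at most $\delta/2$. A manifold of volume at most $V$ has at most $CV$ cusps. So every piece becomes thick within this number of applications.

Each application produces a triangulation with $\poly(V/\varepsilon)$ tetrahedra, regardless of the size of the previous one. Hence normalizing adds $\poly(t)$ to the weight. The resulting hyperbolic pieces have total volume at most $v(M)+\delta/2$.

We first normalize $X$. From then on, all triangulated pieces are thick and $\Phi\le v(X)+\delta/2$.

\paragraph{Filling a cusp.}
Suppose that some system has a hyperbolic piece $N$, and fix a solution of it. Let $N'$ be the union of $N$ and those of its outer sides that are solid tori. By $(*)$, either $N'=S^3$ or $\partial N'$ is compressible in $N'$. By the $2\pi$-theorem, one of these solid tori has a meridian $\alpha$ of length at most $2\pi$.

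Since $N$ is thick, $\alpha$ has size $\poly(t)$, and $N(\alpha)$ has a triangulation with $\poly(t)$ tetrahedra. Apply Claim~\ref{cl:split}. Merge $N$ and the new fixed leaf into the piece $N(\alpha)$, and normalize it. The weight grows by $\poly(t)$. By Claim~\ref{cl:volume}(a), $\Phi$ drops by at least $\delta/2$.

The polynomials here are the same at every step, because the size of a thick piece is bounded in terms of $V$ alone. After $O(t)$ steps no hyperbolic piece is left, and the total weight is $\poly(t)$. By Claim~\ref{cl:graph}, every system in the family has a solution of size at most $2^{\poly(t)}$. The bases of the free leaves have never changed, so these solutions together give the required filling of $X$.\qed

\section{The certificate}\label{sec:cert}

Theorem~\ref{thm:slopes} does not immediately give Theorem~\ref{thm:np}. The usual triangulation of a filling along a slope with $b$ bits can need about $2^b$ tetrahedra. We therefore avoid triangulating the solid tori.

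By layering and folding, we can add polynomially many tetrahedra so that every boundary torus consists of two triangles~\cite{JR}. We assume this from now on. On such a torus, a family of essential normal curves is determined by its slope and its number of components. An \emph{octagonal} surface consists of normal discs and exactly one octagon.

Let $X$ have $p$ tetrahedra and $k$ boundary tori. Let $F$ be a connected normal or octagonal surface, and let $J$ be a set of boundary tori. Suppose that $\partial F$ is a nonempty family of essential curves on each torus of $J$. Let $X_J$ be the filling of $J$ along these curves, and let $\hat F\subset X_J$ be $F$ capped off with meridian discs. We call the pair $(F,J)$ \emph{useful} if:
\begin{itemize}
\item $\hat F$ is a sphere or a disc; and
\item $J\ne\emptyset$, or $F$ is normal and contains a quadrilateral.
\end{itemize}
Given the coordinates of $F$ in binary, this can be checked in polynomial time by the algorithm of Agol, Hass and Thurston~\cite{AHT}.

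\begin{claim}\label{cl:crush}
From a useful pair one can compute in polynomial time toral manifolds $X_i$, with $p_i$ tetrahedra and $k_i$ boundary tori of two triangles each, such that
\[
\sum_i(p_i+10k_i)<p+10k .
\]
Moreover, $X_J$ is the connected sum of the $X_i$ and of some copies of $S^1\times D^2$, $S^1\times S^2$, $\RP^3$ and $L(3,1)$.
\end{claim}

\begin{proof}
Cut $X_J$ along $\hat F$ and collapse each of its two copies to a point. We use the names of the resulting cells from~\cite{Bu}. A tetrahedron with only triangles of $F$ leaves one tetrahedron and some footballs. A tetrahedron with quadrilaterals leaves footballs and two purses.

There are two further kinds of cells. These are the two cells next to the octagon, and the slabs into which the meridian discs cut the solid tori. All of them are balls bounded by bigons and triangles. Each cell next to the octagon has two triangles. The slabs of one solid torus have two triangles in total, namely the central parts of the two boundary faces. Cone each of these balls from an interior point. The cone over a triangle is a tetrahedron, and the cone over a bigon is a bigonal pyramid.

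Now all cells are of the types that occur in Burton's analysis of crushing~\cite{Bu}. There are at most $p+3+2|J|$ tetrahedra, and at most $p-1$ if $J=\emptyset$. Flatten all the other cells. By~\cite{Bu}, this is a sequence of local moves, each of which can only:
\begin{itemize}
\item undo a connected sum or cut along a disc;
\item fill a boundary sphere with a ball;
\item delete a ball, $S^3$, $\RP^3$, $L(3,1)$ or $S^1\times S^2$.
\end{itemize}
Every remaining boundary component comes from its own torus outside $J$ and has two triangles. Cap off those that are spheres, using two tetrahedra for each. Both assertions follow.

The new face pairings are found by following chains of flattened cells. There are at most $2p$ purses. A chain of bigonal pyramids follows a strip between parallel normal arcs, on a torus of $J$ or on the boundary of the tetrahedron with the octagon. Its other end can be computed in polynomial time by~\cite{AHT}.
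\end{proof}

A triangulation is \emph{$0$-efficient} if its only normal spheres and discs are vertex links. Then the manifold is irreducible and has incompressible boundary. We need the following theorem from~\cite{MSTW}, where it is obtained from the results of Li~\cite{Li} and of Bachman, Derby-Talbot and Sedgwick~\cite{BDS}.

\begin{quote}
Let the exterior $X$ of a nonempty link in $S^3$ have a $0$-efficient triangulation. Then $X$ contains a connected planar surface whose boundary is a nonempty family of essential curves, all but at most one of them meridians. The surface is normal, octagonal, or normal except for one tube joining two normal discs.
\end{quote}

\begin{claim}\label{cl:useful}
A positive instance $X$ with nonempty boundary has a useful pair $(F,J)$ such that $F$ has coordinates at most $2^{\poly(p)}$ and $X_J$ embeds in $S^3$.
\end{claim}

\begin{proof}
A vertex link is never a proper summand of a connected surface, as it would split off as a component. Suppose that the triangulation is not $0$-efficient. Take a normal sphere or disc that is not a vertex link. One of its fundamental summands $F$ has positive Euler characteristic. Then $(F,\emptyset)$ is as required.

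Now assume $0$-efficiency. Fill $X$ to $S^3$ as in Theorem~\ref{thm:slopes}, and take the planar surface $P$ quoted above. It is not a disc, so its boundary contains a meridian. If $P$ has a tube, compress the tube and keep a component whose boundary contains a meridian.

If $P$ has a boundary curve that is not a meridian, then this is the only curve of $\partial P$ on its torus $T_0$. Its slope is the one that is null-homologous after all the other tori are filled. So all boundary slopes of $P$ have size at most $2^{\poly(p)}$.

Consider the nonnegative integer solutions of the matching equations that use only disc types of $P$, and whose boundary on each torus is a multiple of the slope of $P$ there. They are defined by $O(p)$ linear equations with coefficients at most $2^{\poly(p)}$. Write $P$ as a sum of irreducible solutions. These are connected surfaces with coordinates at most $2^{\poly(p)}$; see~\cite{HLP,GS}.

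The Euler characteristic plus the number of meridians in the boundary is additive, and it is positive on $P$. So it is positive on some summand $F$. Let $J$ be the set of tori other than $T_0$ met by $F$. Then $X_J\subset S^3$, and $\hat F$ is a sphere or a disc. It remains to show that $J\neq\emptyset$.

Otherwise $F$ is a disc with essential boundary, or a sphere. The first is impossible, since $\partial X$ is incompressible. If $F$ is a normal sphere, then it is a vertex link, which is impossible as well. If $F$ is an octagonal sphere, normalize it on the side containing $\partial X$, using $F$ as a barrier~\cite{JR}. This yields a normal sphere that separates $F$ from $\partial X$. It is not a vertex link, because the neighborhood of an interior vertex contains neither an octagon nor $\partial X$. This contradicts $0$-efficiency.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
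For a closed $X$, use the certificate of~\cite{Sch,Iv}. Otherwise the certificate consists of a useful pair $(F,J)$ and, recursively, certificates for the manifolds $X_i$ of Claim~\ref{cl:crush}. The verifier also checks that $H_1(\partial X_J)\to H_1(X_J)$ is onto. This is integer linear algebra on numbers with polynomially many bits.

If the check succeeds, then $X_J$ has no summand $S^1\times S^2$, $\RP^3$ or $L(3,1)$. So if all $X_i$ embed in $S^3$, then $X_J$ does, and hence so does $X$.

Conversely, let $X$ be positive, and take the pair from Claim~\ref{cl:useful}. Since $X_J$ embeds in $S^3$, the check succeeds and all $X_i$ are positive. The sum of $p+10k$ over the current manifolds decreases at each step. Hence there are polynomially many steps, each applied to a triangulation of polynomial size.
\end{proof}

\section{2-complexes and higher genus}\label{sec:complexes}

\begin{proof}[Proof of Corollary~\ref{cor:complex}]
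A thickening of a $2$-complex $K$ is specified by embeddings of the vertex links in $2$-spheres that agree along the edges. From these data one computes a triangulation of the thickening in polynomial time; see~\cite{MSTW}. Guess the data, check that the thickening is orientable and bounded by spheres and tori, cap off the spheres, and apply Theorem~\ref{thm:np}.

By Alexander duality, the genera of the boundary components of a regular neighborhood of $K$ in $S^3$ sum to the first Betti number of $K$. This gives the second statement.

For hardness, a triangulated manifold $X$ with boundary embeds in $S^3$ if and only if the $2$-skeleton of a suitable subdivision does~\cite{MSTW,dMRST}. If $X$ is toral and embedded, then a regular neighborhood of this skeleton is $X$ with some balls removed.
\end{proof}

We do not prove that embeddability in $\R^3$ is in NP for all $2$-complexes. When the boundary has higher genus, the manifold may contain interval bundles over surfaces with large mapping class groups. These carry no volume, and a meridian that is short on the hyperbolic part may still cross them in a complicated way. Our argument does not control this, and the general problem remains open.

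\begin{thebibliography}{99}\small

\bibitem{AHT} I. Agol, J. Hass and W. Thurston, The computational complexity of knot genus and spanning area, \emph{Trans. Amer. Math. Soc.} 358 (2006).

\bibitem{AL} I. Agol and Y. Liu, Presentation length and Simon's conjecture, \emph{J. Amer. Math. Soc.} 25 (2012).

\bibitem{AST} I. Agol, P. Storm and W. Thurston, Lower bounds on volumes of hyperbolic Haken 3-manifolds, \emph{J. Amer. Math. Soc.} 20 (2007).

\bibitem{BDS} D. Bachman, R. Derby-Talbot and E. Sedgwick, Almost normal surfaces with boundary, \emph{Contemp. Math.} 560 (2011).

\bibitem{BaH} C. B\"ar and B. Hanke, Boundary conditions for scalar curvature, in \emph{Perspectives in Scalar Curvature}, World Scientific, 2023.

\bibitem{BFR} T. Bl\"asius, S. D. Fink and I. Rutter, Synchronized planarity with applications to constrained planarity problems, \emph{ACM Trans. Algorithms} 19 (2023).

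\bibitem{BH} S. Bleiler and C. Hodgson, Spherical space forms and Dehn filling, \emph{Topology} 35 (1996).

\bibitem{Bow} B. Bowditch, Bilipschitz triangulations of riemannian manifolds, preprint, 2020.

\bibitem{BM} R. Brooks and J. P. Matelski, Collars in Kleinian groups, \emph{Duke Math. J.} 49 (1982).

\bibitem{Bu} B. Burton, A new approach to crushing 3-manifold triangulations, \emph{Discrete Comput. Geom.} 52 (2014).

\bibitem{Fox} R. Fox, On the imbedding of polyhedra in 3-space, \emph{Ann. of Math.} 49 (1948).

\bibitem{FK} R. Fulek and J. Kyn\v{c}l, Hanani--Tutte for approximating maps of graphs, \emph{Proc. SoCG} 2018; arXiv:1705.05243.

\bibitem{FT} R. Fulek and C. D. T\'oth, Atomic embeddability, clustered planarity, and thickenability, \emph{J. ACM} 69 (2022).

\bibitem{GS} J. von zur Gathen and M. Sieveking, A bound on solutions of linear integer equalities and inequalities, \emph{Proc. Amer. Math. Soc.} 72 (1978).

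\bibitem{HLP} J. Hass, J. Lagarias and N. Pippenger, The computational complexity of knot and link problems, \emph{J. ACM} 46 (1999).

\bibitem{HT} J. Hopcroft and R. Tarjan, Efficient planarity testing, \emph{J. ACM} 21 (1974).

\bibitem{Iv} S. Ivanov, The computational complexity of basic decision problems in 3-dimensional topology, \emph{Geom. Dedicata} 131 (2008).

\bibitem{JR} W. Jaco and J. H. Rubinstein, 0-efficient triangulations of 3-manifolds, \emph{J. Differential Geom.} 65 (2003).

\bibitem{JS} W. Jaco and E. Sedgwick, Decision problems in the space of Dehn fillings, \emph{Topology} 42 (2003).

\bibitem{JT} W. Jaco and J. Tollefson, Algorithms for the complete decomposition of a closed 3-manifold, \emph{Illinois J. Math.} 39 (1995).

\bibitem{Ki} S. King, How to make a triangulation of $S^3$ polytopal, \emph{Trans. Amer. Math. Soc.} 356 (2004).

\bibitem{KR} T. Kobayashi and Y. Rieck, A linear bound on the tetrahedral number of manifolds of bounded volume (after J{\o}rgensen and Thurston), \emph{Contemp. Math.} 560 (2011).

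\bibitem{Ko} S. Kojima, Isometry transformations of hyperbolic 3-manifolds, \emph{Topology Appl.} 29 (1988).

\bibitem{La} M. Lackenby, The efficient certification of knottedness and Thurston norm, \emph{Adv. Math.} 387 (2021).

\bibitem{Li} T. Li, Thin position and planar surfaces for graphs in the 3-sphere, \emph{Proc. Amer. Math. Soc.} 138 (2010).

\bibitem{MSTW} J. Matou\v{s}ek, E. Sedgwick, M. Tancer and U. Wagner, Embeddability in the 3-sphere is decidable, \emph{J. ACM} 65 (2018).

\bibitem{dMRST} A. de Mesmay, Y. Rieck, E. Sedgwick and M. Tancer, Embeddability in $\R^3$ is NP-hard, \emph{J. ACM} 67 (2020).

\bibitem{Mi} A. Mijatovi\'c, Triangulations of fibre-free Haken 3-manifolds, \emph{Pacific J. Math.} 219 (2005).

\bibitem{Mo} L. Moser, Elementary surgery along a torus knot, \emph{Pacific J. Math.} 38 (1971).

\bibitem{MNU} A. Myasnikov, A. Nikolaev and A. Ushakov, Knapsack problems in groups, \emph{Math. Comp.} 84 (2015).

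\bibitem{Sch} S. Schleimer, Sphere recognition lies in NP, \emph{Proc. Sympos. Pure Math.} 82 (2011).

\bibitem{So} T. Soma, The Gromov invariant of links, \emph{Invent. Math.} 64 (1981).

\bibitem{Th} W. Thurston, \emph{The Geometry and Topology of Three-Manifolds}, Princeton lecture notes, 1979.

\bibitem{Wh} M. White, A diameter bound for closed, hyperbolic 3-manifolds, arXiv:math/0104192.

\end{thebibliography}

\end{document}
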